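\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}\newcommand{\p}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{On uniform positivity of tangent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Ou, on a $\Q$-factorial log canonical projective variety with $-K_X$ nef, every torsion-free quotient $Q$ of the tangent sheaf has pseudoeffective first Chern class. We show that on $\ep$-lc varieties this positivity has a gap. Either $Q$ is trivial along a covering family of $K_X$-negative curves, or $c_1(Q)+\delta K_X$ is pseudoeffective, where $\delta>0$ depends only on $\ep$ and on the corank of $Q$. For manifolds we also find the best dimension-free form of the accompanying Chern class inequality. It is $c_2\geqslant 0.30896\ldots\,c_1^2$, with a constant built from Sylvester's sequence.
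\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since Miyaoka's work \cite{Miy87}, one has asked how much of the positivity of $\pm K_X$ is inherited by the cotangent or tangent sheaf of a projective variety $X$. When $-K_X$ is nef, the basic answer is the following theorem of Ou, which settled a conjecture of Peternell (see \cite[Theorem 1.4 and Corollary 1.5]{Ou}).

\begin{thm}\label{thm-Ou}
Let $X$ be a $\Q$-factorial log canonical complex projective variety of dimension $n$ with $-K_X$ nef. Then $c_1(Q)\cdot\alpha\geqslant0$ for every torsion-free quotient $Q$ of $T_X$ and every movable curve class $\alpha$. If $X$ is smooth in codimension $2$, then $c_2(T_X)\cdot H_1\cdots H_{n-2}\geqslant0$ for all nef divisors $H_i$.
\end{thm}

K\"ahler versions are studied in \cite{FGSW} and \cite{IJZ}, and strict positivity for Fano pairs in \cite{JLR}. Quantitative bounds for subsheaves of rank one were obtained in \cite{LL}, \cite{JLL} and \cite{Liu}. They lead to the next theorem of H.~Liu (see \cite[Theorem 1.2]{Liu}), in which $\hat c_2$ is the orbifold Chern class.

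\begin{thm}\label{thm-Liu}
Let $X$ be an $\ep$-lc projective variety of dimension $n\geqslant 2$ with $-K_X$ nef, where $0<\ep\leqslant1$. Then for all nef divisors $H_i$,
$$\hat c_2(X)\cdot H_1\cdots H_{n-2}\geqslant\frac{\ep}{2(1+\ep)}\,c_1(X)^2\cdot H_1\cdots H_{n-2}.$$
\end{thm}

Our first result strengthens Theorem \ref{thm-Ou} for quotients of every rank. The gain does not depend on the dimension or on the Picard number, and $-K_X$ need not be big.

\begin{thm}\label{thm-gap}
For every integer $r\geqslant1$ and every rational $0<\ep\leqslant1$ there is $\delta=\delta(r,\ep)>0$ with the following property. Let $X$ be a $\Q$-factorial $\ep$-lc complex projective variety with $-K_X$ nef, and let $T_X\to Q$ be a non-zero torsion-free quotient whose kernel has rank $r$. Then exactly one of the following holds:
\begin{enumerate}
\item $c_1(Q)\cdot\alpha\geqslant\delta\,(-K_X\cdot\alpha)$ for every movable curve class $\alpha$;
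\item there is a covering family of projective curves whose general member $C$ lies in the locus where $X$ is smooth and $Q$ is locally free, and is such that $K_X\cdot C<0$ and $Q|_C$ is trivial.
\end{enumerate}
For canonical singularities one can take $\delta(1,1)=\frac12$ and $\delta(2,1)=\frac16$.
\end{thm}

In case (2), which occurs for instance on $\p^r\times Y$, no positive constant can work in (1). The case $r=1$ is essentially contained in \cite{LL}, \cite{JLL} and \cite{Liu}.

Put $t_0=1$, $s_i=t_{i-1}+1$ and $t_i=s_it_{i-1}$. Then $(s_i)=(2,3,7,43,\dots)$ is Sylvester's sequence, and $\sum_{i\leqslant r}1/s_i=1-1/t_r$. The weighted projective space $\p(1,1,2t_r/s_1,\dots,2t_r/s_r)$ is Gorenstein and canonical. The pencil of the first two coordinates defines a quotient with $c_1(Q)\equiv-K_X/t_r$. Hence $\delta(r,1)\leqslant1/t_r$, and the two values in the theorem are optimal. For $r\geqslant3$ our constant is not explicit, and we do not determine the optimal one.

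For the second Chern class of a manifold we do obtain the optimal constant. Theorem \ref{thm-Ou} gives $0$ and Theorem \ref{thm-Liu} gives $\frac14$. Iwai, Jiang and Liu \cite[Section 1]{IJL} proposed $\frac13$ for terminal weak Fano varieties and $H_i=-K_X$.

\begin{thm}\label{thm-c2}
Let $X$ be a complex projective manifold of dimension $n\geqslant2$ with $-K_X$ nef. Then for all nef divisors $H_1,\dots,H_{n-2}$,
$$c_2(T_X)\cdot H_1\cdots H_{n-2}\geqslant\gamma_\infty\,c_1(T_X)^2\cdot H_1\cdots H_{n-2},$$
where
$$\gamma_\infty=\frac12\Big(1-\sum_{i\geqslant1}\frac1{s_i^2}\Big)=0.30896\ldots$$
No larger constant is valid in all dimensions, even for toric weak Fano manifolds and $H_i=-K_X$.
\end{thm}

In particular the value $\frac13$ fails, and it does so already for a smooth fourfold.

The proofs use the two ingredients of \cite{Ou}, which are the algebraicity criterion of Campana and P\u aun and a positivity result of Druel. We add Birkar's boundedness theorem and Filipazzi's canonical bundle formula. The idea of trading a part of $-K_X$ for horizontal exceptional divisors comes from \cite{LL}. The idea of producing further horizontal divisors from an Atiyah extension comes from \cite{Liu}.

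Here is an outline. A quotient violating (1) gives a foliation with algebraic leaves, and a minimal model program on a general leaf produces the curves in (2). A manifold violating Theorem \ref{thm-c2} carries a tower of fibrations by rational curves. Roughly, if one base in the tower is $\frac1t$-lc, then the next one is $\frac1{t(t+1)}$-lc, and this is where Sylvester's sequence enters. The violation forces a large divisor made of double components of fibers of the first fibration. The smoothness of $X$ rules this out.

Section \ref{s-pre} fixes notation, and Theorem \ref{thm-gap} is proved in Section \ref{s-gap}. Sections \ref{s-fib} and \ref{s-step} treat one floor of the tower. The inequality of Theorem \ref{thm-c2} is proved in Section \ref{s-c2}, and its optimality in Section \ref{s-ex}.

\section{Preliminary}\label{s-pre}

All varieties are complex. We write $x\preceq y$ if $y-x$ is pseudoeffective. A \emph{fibration} is a surjective morphism of projective manifolds with connected fibers. On the variety $X$ we always put $L=-K_X$.

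\subsection{Slopes and foliations}
Given a movable class $\alpha$ on a $\Q$-factorial projective variety, we put $\deg\cV=c_1(\cV)\cdot\alpha$. The \emph{slopes} of a torsion-free sheaf are those of its Harder--Narasimhan factors, repeated according to their ranks. A morphism $\cV\to\cV'$ is zero if $\mu_{\min}(\cV)>\mu_{\max}(\cV')$, and $\mu_{\min}$ is additive on tensor products modulo torsion \cite{GKP}.

\begin{thm}[{\cite[Theorem 1.1]{CP}; see \cite[Proposition 2.2]{Ou} for the reduction to the smooth case}]\label{thm-CP}
A foliation $\cF$ with $\mu_{\min}(\cF)>0$ is algebraically integrable, and the closure of a general leaf is rationally connected.
\end{thm}

\begin{prop}\label{prop-Druel}
Let $g\colon Z\to Y$ be a fibration with foliation $\cG$ and very general fiber $F$. Let $\Theta$ be an effective $\Q$-divisor with $(F,\Theta|_F)$ log canonical, and let $M$ be a nef $\Q$-divisor. If $(K_Z+\Theta+M)|_F$ is pseudoeffective, then so is $K_\cG+\Theta+M$.
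\end{prop}

\begin{proof}
Let $H$ be ample and let $\Delta\sim_\Q M+\eta H$ be general, with $\eta>0$ rational. Then $(K_Z+\Theta+\Delta)|_F$ is big. By \cite[Proposition 4.1]{Dru}, in the form \cite[Proposition 3.1]{Ou}, the class $K_\cG+\Theta+\Delta$ is pseudoeffective. Let $\eta$ tend to $0$.
\end{proof}

For a line bundle $H$ on a manifold $X$, the differential operators of order at most one on $H$ form the Atiyah extension
$$0\to\cO_X\to\cA_H\to T_X\to0.$$
It is a sheaf of Lie algebras. A lifting to $\cA_H$ of a subsheaf of $T_X$ is a connection on $H$ along that subsheaf.

\subsection{Anti-nef pairs}
An \emph{anti-nef pair} $(Y,B)$ is a projective manifold with a $\Q$-divisor $B$, not necessarily effective, such that $M=-(K_Y+B)$ is nef. We denote by $A(E)$ the log discrepancy of a prime divisor $E$ on or over $Y$. The pair is \emph{$\ep$-lc}, with $0<\ep\leqslant 1$, if $A(E)\geqslant\ep$ for all $E$. Whenever we blow up $Y$, we take the crepant pull-back of $B$.

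Let $Y\dashrightarrow Y'$ be dominant. We call $E$ \emph{vertical} if $\ord_E$ is non-trivial on $\C(Y')$. The restriction is then $e(E)\ord_{E'}$ for a prime divisor $E'$ over $Y'$, and we say that $E$ \emph{lies over $E'$ with multiplicity $e(E)$}. The following is \cite[Theorem 1.4]{Fil} for the generalized sub-pair $(Y,B+M)$.

\begin{thm}\label{thm-Fil}
Let $(Y,B)$ be an $\ep$-lc anti-nef pair, and let $Y\to Y'$ be a fibration with $\dim Y'>0$ for which the horizontal part of $B$ is effective. After blowing up $Y'$, there is an anti-nef pair $(Y',B')$ whose log discrepancies are
$$A'(E')=\min\{A(E)/e(E)\mid E\text{ lies over }E'\}.$$
\end{thm}

\section{Uniform positivity of tangent sheaves}\label{s-gap}

We begin with a statement that will be applied to a general leaf.

\begin{prop}\label{prop-leaf}
For $r$ and $\ep$ as in Theorem \ref{thm-gap}, there is a rational $\delta_0=\delta_0(r,\ep)\in(0,1)$ with the following property. Let $F$ be a projective manifold of dimension $r$, let $B$ be a reduced simple normal crossing divisor, and let $L$ be a nef $\Q$-divisor. Assume that $K_F+B+L\equiv D$, where $D\geqslant\ep B$ is supported on $B$. If $D-\delta_0L$ is not pseudoeffective, then $F$ has a covering family of curves whose general member $C$ satisfies $C\cap B=\emptyset$ and $L\cdot C>0$.

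One can take $\delta_0(1,\ep)=\frac\ep{1+\ep}$ and $\delta_0(2,1)=\frac16$.
\end{prop}

\begin{proof}
\emph{Arbitrary $r$.} By \cite[Theorem 1.1]{Bir}, the $\frac\ep2$-lc Fano varieties of dimension at most $r$ are bounded. So they carry complete intersection curves of very ample divisors whose anticanonical degree is at most some integer $N=N(r,\ep)$. Define $\delta_0$ by $\delta_0/(1-\delta_0)=\ep/(2N)$.

Let $H$ be a small ample $\Q$-divisor and let $\Delta\sim_\Q(1-\delta_0)L+H$ be general. The pair $(F,(1-\frac\ep2)B+\Delta)$ is $\frac\ep2$-lc. Its log canonical class is $D-\frac\ep2B-\delta_0L+H$, which is not pseudoeffective. By \cite{BCHM}, a minimal model program $F\dashrightarrow F'$ ends with a Mori fiber space, whose general fiber is an $\frac\ep2$-lc Fano variety. A general curve $C$ as above in such a fiber avoids any given subset of codimension two of $F'$. Thus $F\dashrightarrow F'$ is an isomorphism near $C$, and we regard $C$ as a curve in $F$. The log canonical class is negative on $C$, so
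$$(1-\delta_0)L\cdot C<N,\qquad \tfrac\ep2B\cdot C\leqslant(D-\tfrac\ep2B)\cdot C<\delta_0L\cdot C<\tfrac\ep2 .$$
Hence $B\cdot C=0$ and $L\cdot C>0$.

\emph{The case $r=1$.} If $B=0$, take $C=F$. Otherwise $\deg D\geqslant\ep$ and $\deg L\leqslant1+\deg D$, so that $\deg D\geqslant\frac\ep{1+\ep}\deg L$.

\emph{The case $r=2$, $\ep=1$.} Take $\delta_0=\frac16$ and run instead the program for $K_F+B+\Delta$. We get a birational morphism $h\colon F\to G$ to a Mori fiber space, with $(G,B_G)$ dlt. Here the subscript denotes push-forward. If $G$ is fibered over a curve, the general fiber is disjoint from $B$ by the case $r=1$, and we are done. If $\rho(G)=1$ and $B_G=0$, we take general hyperplane sections.

It remains to exclude the case $\rho(G)=1$, $B_G\neq0$. Here $L_G-6D_G$ is ample, so each component $E$ of $B_G$ satisfies
\begin{equation}\label{eq-5}
2\geqslant-(K_G+B_G)\cdot E>5D_G\cdot E.
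\end{equation}
A second component would meet $E$ at a smooth point and give $D_G\cdot E\geqslant1$. Hence $B_G=E\cong\p^1$ and $D_G=aE$ with $a\geqslant1$. Since $B-D\leqslant0$ and $K_F+B-D\equiv-L$, the negativity lemma shows that all log discrepancies of $(G,(1-a)E)$ are at least $1$.

Along $E$ the pair $(G,E)$ is locally toric, with cyclic quotient points of orders $m_i$ \cite[Theorem 4.15]{KM}. We have $-(K_G+E)\cdot E=2-\sum(1-1/m_i)$, and $E^2\in\sum q_i/m_i+\Z$ with $q_i$ prime to $m_i$. So there are at most three singular points on $E$. If there are three, their orders are $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Then $-(K_G+E)\cdot E$ is $\frac1m$, $\frac16$, $\frac1{12}$ or $\frac1{30}$, and $E^2$ is a positive integer multiple of this number. This contradicts \eqref{eq-5}.

Thus two points of $E$, of orders $m_1\leqslant m_2$ (possibly $1$), account for all the singularities. Glue their cones $\langle w,v_1\rangle$ and $\langle w,v_2\rangle$ in $\Z^2$ along the primitive vector $w$ of $E$. Shearing one cone changes the self-intersection of the toric curve of $w$ by an arbitrary integer, so we can make it equal to $E^2$. Then $v_1/m_1+v_2/m_2+(E^2)w=0$. Rescale this relation as
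$$c_1v_1+c_2v_2+c_0\,w/a=0,\qquad c_0+c_1+c_2=1,\quad c_1\geqslant c_2 .$$
The log discrepancy is linear on each cone and equals $1$ at $v_1$, $v_2$ and $w/a$. The lattice points $-v_1$ and $-v_1-v_2$ lie in these cones, and its values there are $(1-c_1)/c_1$ and $(1-2c_2)/c_2$. Both are at least $1$. Hence $c_1\leqslant\frac12$, $c_2\leqslant\frac13$ and $c_0\geqslant\frac16$. But \eqref{eq-5} reads $c_1+c_2>5c_0$, a contradiction.
\end{proof}

Let $X$ be as in Theorem \ref{thm-gap}. Let $\cG$ be an algebraically integrable foliation of rank $r$ and let $\Sigma$ be an effective Weil divisor. Choose a log resolution $\pi\colon Z\to X$ of $(X,\Sigma)$ on which $\cG$ is given by a fibration $g\colon Z\to Y$. Let $B_Z$ be the reduced sum of the exceptional divisors and the strict transform of $\Sigma$. Let $F$ be a very general fiber of $g$, and put $B=B_Z|_F$.

\begin{prop}\label{prop-fol}
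Either $K_\cG+\Sigma+(1-\delta_0(r,\ep))L$ is pseudoeffective, or $F$ has a covering family of curves whose general member $C$ satisfies $C\cap B=\emptyset$ and $\pi^*L\cdot C>0$.
\end{prop}

\begin{proof}
The class $K_Z+B_Z+\pi^*L$ is represented by a divisor with support $B_Z$ and coefficients at least $\ep$. If there are no such curves, Proposition \ref{prop-leaf} shows that $K_F+B+(1-\delta_0)\pi^*L|_F$ is pseudoeffective. Apply Proposition \ref{prop-Druel} and push forward to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gap}]
The class of the curves in (2) violates (1), so the two cases exclude each other. Put $\delta(1,\ep)=\delta_0(1,\ep)$. For $r\geqslant2$ put
$$\delta(r,\ep)=\min_{0\leqslant k\leqslant r}\frac{\delta_0(k,\ep)}{2(r-k)+1},\qquad\text{where }\delta_0(0,\ep)=1.$$
In particular $\delta(2,1)=\min\{\frac15,\frac16,\frac16\}=\frac16$.

Let $\cF$ be the kernel of $T_X\to Q$, and suppose that (1) fails for $\alpha$. By Theorem \ref{thm-Ou} we may scale $\alpha$ so that $\deg L=1$ and $0\leqslant\eta<\delta$, where $\eta=\deg Q$. The same theorem gives $\mu_{\max}(Q)\leqslant\eta$. It also shows that every torsion-free quotient $\cF/\cF'$ has degree $\deg(T_X/\cF')-\eta\geqslant-\eta$.

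If $r=1$, put $\cG=\cF$. This is a foliation of positive degree. If $r\geqslant2$, let $\cG$ be the term of the Harder--Narasimhan filtration of $T_X$ formed by the slopes greater than $2\eta$. Then $\cG\subseteq\cF$ and $\mu_{\max}(T_X/\cG)\leqslant2\eta$. In both cases the rank $k$ of $\cG$ satisfies
$$\deg(K_\cG+L)=\deg(T_X/\cG)\leqslant\eta+2\eta(r-k)<\delta_0(k,\ep).$$
Hence $k\geqslant1$. For $r\geqslant2$ the bracket $\bigwedge^2\cG\to T_X/\cG$ vanishes for reasons of slope. So $\cG$ is an algebraically integrable foliation by Theorem \ref{thm-CP}.

Proposition \ref{prop-fol}, with $\Sigma=0$, now provides curves $C\subseteq F\setminus B$ with $\pi^*L\cdot C>0$. Since the Hilbert scheme has countably many components, such curves form a covering family. The map $\pi$ is an isomorphism near $C$, so $C$ lies in the smooth locus of $X$.

The bracket also induces a linear map $\cG\otimes(\cF/\cG)\to Q$. Its source is zero or has minimal slope greater than $2\eta-\eta\geqslant\mu_{\max}(Q)$, so the map vanishes. Thus $\cF/\cG$ is invariant under the Bott connection. Away from $B_Z$ and over a dense open subset of $Y$, it is therefore the pull-back of a subbundle of $T_Y$. There $Q$ is the pull-back of a vector bundle, and so $Q|_C$ is trivial.
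\end{proof}

\section{Fibrations by rational curves}\label{s-fib}

In this section $(Y,B)$ is an $\ep$-lc anti-nef pair, and $g\colon Y\to Y'$ is a fibration with general fiber $C\cong\p^1$ and foliation $\cG$. We assume that the horizontal part of $B$ is effective. We are also given a prime divisor $P$ with $P\cdot C=1$, and we put $\lambda=A(P)\leqslant1$. For vertical $E$ we put $\psi(E)=A(E)/e(E)$.

\subsection{Vertical divisors}
Fix a prime divisor $E'$ over $Y'$. After blowing up, it lies on $Y'$ and has a local equation $y$. Embed $\C(Y')$ in $\K=\overline{\C(E')}((y))$, and let $v$ be the valuation of the field $\overline\K$ of Puiseux series. Write $\C(Y)=\C(Y')(z)$ with $P=\{z=\infty\}$.

We use the standard description of vertical divisors by discs. The valuations $\ord_E/e(E)$, for $E$ lying over $E'$, are exactly the restrictions of the Gauss valuations
$$\textstyle\sum h_i(z-c)^i\longmapsto\min_i\{v(h_i)+i\theta\},\qquad c\in\overline\K,\ \theta\in\Q.$$
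The number $\theta=\theta(E)$ is determined by $E$. We may delete from $c$ all terms of exponent at least $\theta$. Then $e(E)$ is the least common denominator of $\theta$ and of the exponents in $c$. We call $E$ \emph{monomial} if this truncated $c$ lies in $\K$. We write $\psi(c,\theta)$ for $\psi(E)$.

Take finitely many pairs $(c,\theta)$, and blow up so that their divisors lie on $Y$. Over $\operatorname{Spec}\cO_{Y',E'}$, the variety $Y$ is a regular ruled surface with $H^1(\cO)=0$. So the nef divisor $M$ is semiample there \cite[Theorem 12.1]{Lip}, and $M\sim_\Q\Delta$ with $\Delta$ effective and horizontal. Then $-(B+\Delta)$ is the divisor of a multivalued form $h\prod(z-c_i)^{-b_i}dz\wedge\omega$. Here $\omega$ generates $K_{Y'}+E'$, and a power of $h$ lies in $\C(Y')$. The weighted set $(c_i,b_i)$ is Galois invariant, with $b_i\geqslant0$ and $\sum b_i\leqslant1+\lambda$. Logarithmic orders of forms, divided by $e(E)$, are unchanged by finite base change. Hence, on the chosen pairs,
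\begin{equation}\label{eq-psi}
\psi(c,\theta)=v(h)+\theta-\sum b_i\min\{\theta,v(c-c_i)\},
\end{equation}
where the term $\theta$ is the contribution of $dz\wedge\omega$.

This has two consequences. First, the slopes of \eqref{eq-psi} in $\theta$ lie in $[-\lambda,1]$. If $c\in\K$ and $j\geqslant1$, $l$ are integers, the multiplicity of $(c,l/j)$ divides $j$. Therefore
\begin{equation}\label{eq-round}
\ep\leqslant j\psi(c,l/j)\leqslant j\psi(c,\theta)+\max\{l-j\theta,\ \lambda(j\theta-l)\}.
\end{equation}
Second, let $E$ be non-monomial. Let $\theta_0<\theta$ be the first non-integral exponent of $c$, with denominator $e_0\geqslant2$. The divisor $E_0$ of $(c,\theta_0)$ is monomial of multiplicity $e_0$. The set $\{c'\mid v(c'-c)>\theta_0\}$ has $e_0$ disjoint conjugates, so it carries weight at most $2/e_0$. Hence
\begin{equation}\label{eq-nonmon}
\psi(E)\geqslant\psi(E_0)+(1-2/e_0)(\theta-\theta_0),\qquad\theta-\theta_0\geqslant1/e(E).
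\end{equation}

\subsection{Singularities of the base}
For $\ep=1$, part (1) of the next lemma is a case of \cite{HJL}, and the optimal bound in terms of $\ep$ alone is in \cite{Chen}. We need the dependence on $\lambda$. The use of Minkowski's theorem is modeled on the theory of lattice simplices, see \cite{Ave}.

\begin{lemma}\label{lem-base}
Let $E$ be a vertical prime divisor over $Y$.
\begin{enumerate}
\item We have $\psi(E)\geqslant\ep^2/(1+\lambda)$.
\item Let $q\geqslant2$ be an integer and put $\nu=\frac1{q(q+1)}$. Assume that $\ep\geqslant\frac1q-\frac\nu{10}$ and $\lambda\leqslant\frac1q+\frac\nu{10}$. If $\psi(E)\leqslant\nu$ and $e(E)$ divides $q(q+1)$, then $e(E)=q+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq-nonmon} we may assume that $E$ is monomial. Put $\psi=\psi(E)$. The linear forms $j\psi+(l-j\theta)$ and $j\psi-\lambda(l-j\theta)$ in $(j,l)$ have determinant $\pm\psi(1+\lambda)$. If $\psi(1+\lambda)<\ep^2$, Minkowski's theorem gives a non-zero integer point with $j\geqslant0$ at which both forms have absolute value less than $\ep$. Since $\ep\leqslant1$, we have $j\neq0$. This contradicts \eqref{eq-round}.

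(2) The assumptions read $\ep\geqslant(q+0.9)\nu$ and $\lambda\leqslant(q+1.1)\nu$. If $E$ were not monomial, \eqref{eq-nonmon} would give $\psi(E_0)\leqslant2\nu/e_0$, and so $A(E_0)\leqslant2\nu<\ep$. Thus $E$ is monomial, and $e(E)$ is the denominator of $w=\lceil\theta\rceil-\theta\in\nu\Z$.

Taking $(j,l)=(1,\lceil\theta\rceil)$ in \eqref{eq-round} gives $\ep\leqslant\nu+w$, so $w\geqslant q\nu$. If $w=q\nu=\frac1{q+1}$, we are done. Otherwise $w\geqslant\frac1q$. Take $j=\lfloor1/w\rfloor\in[1,q]$ and $l=j\lceil\theta\rceil-1$. Then
$$\ep\leqslant j\nu+\lambda(1-jw),\qquad0\leqslant1-jw<\tfrac1{j+1}.$$
If $j=q$, then $jw=1$ and $\ep\leqslant q\nu$. If $j\leqslant q-1$, convexity in $j$ gives $\ep/\nu\leqslant j+\frac{q+1.1}{j+1}\leqslant q+0.55$. Both are impossible.
\end{proof}

\subsection{Double components on a manifold}

\begin{lemma}\label{lem-double}
Assume moreover that $(Y,B)$ is the crepant pull-back of $(X,0)$ under a birational morphism $\pi\colon Y\to X$, where $X$ is smooth of dimension $n$. Let $T\subseteq T_X$ be the line bundle induced by $\cG$, and let $H_1,\dots,H_{n-2}$ be ample. Let $\Lambda$ be a reduced vertical divisor on $X$ all of whose components $\Gamma$ satisfy
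$$e(\Gamma)=2,\qquad T\cdot\Gamma\cdot H_1\cdots H_{n-2}>0.$$
Then $\Lambda\preceq L-2(T-\pi_*P)$.
\end{lemma}

\begin{proof}
We first show that no component $\Gamma$ is monomial. Otherwise $c\in\K$ and $\theta\in\frac12+\Z$, and $u=(z-c)y^{1/2-\theta}$ is a uniformizer. The residue field of the Gauss valuation on $\K(z)$ is generated over $\overline{\C(E')}$ by the class of $y/u^2$. Changing the uniformizer multiplies this class by a square. So if $u_1\in\C(X)$ is a uniformizer of $\Gamma$, the function $\xi=(y/u_1^2)|_\Gamma$ has odd order at two points of the normalization of each component of a general fiber of $\Gamma\dashrightarrow E'$.

Let $W$ be the intersection of $\Gamma$ with the singular locus of $\operatorname{Supp}\operatorname{div}_X(y)$. Since $X$ is smooth, $\xi$ is a unit times a square near every point of $\Gamma\setminus W$. Take a resolution $\Gamma'$ of $\Gamma$ mapping to $E'$, with induced foliation $\cG'$. Let $\Theta$ be the sum of the horizontal prime divisors of $\Gamma'$ that map into $W$. It has degree at least $2$ on a general leaf, so $K_{\cG'}+\Theta$ is pseudoeffective by Proposition \ref{prop-Druel}.

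The flow of a local generator of $T$ preserves $y$, hence also $\Gamma$ and $W$. It lifts to the normalization of $\Gamma$. The lifted vector field is non-zero, because $T$ is saturated. It is tangent both to the leaves and to the non-exceptional components of $\Theta$. These components are generically transverse to the leaves, so the field vanishes along them. Therefore
$$T\cdot\Gamma\cdot H_1\cdots H_{n-2}\leqslant-(K_{\cG'}+\Theta)\cdot H_1\cdots H_{n-2}\leqslant0,$$
contrary to the assumption.

Now blow up so that, for each $\Gamma$, the divisor $E'$ lies on $Y'$ and the divisor $E_0$ of \eqref{eq-nonmon} lies on $Y$. Since $B\leqslant0$, its horizontal part is zero, and $M\cdot C=2$. By Proposition \ref{prop-Druel}, the class $R=2(K_\cG+P)+M$ is pseudoeffective, and $R\cdot C=0$. Over the generic point of $E'$ we have $K_\cG\sim K_Y+(g^*E')_{\rm red}$. There $K_\cG+2P\sim\sum e(E)\theta(E)E$ and $K_\cG+M\sim\sum A(E)E$, so that
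$$R\sim\sum e(E)\big(\theta(E)+\psi(E)\big)E.$$

Let $N$ be the negative part of the divisorial Zariski decomposition of $R$ \cite[Chapter III]{Nak}. Then $N$ is effective, and $R-N$ is pseudoeffective on $Y$ and on every prime divisor of $Y$. Both have degree zero on $C$. Hence $N$ is vertical, and $R-N$ is numerically trivial on the fiber over a general point of $E'$. By Zariski's lemma there is a constant $c'$, depending on $E'$, such that the coefficient of $E$ in $N$ is $e(E)(\theta(E)+\psi(E)+c')$. This is non-negative for $E_0$. By \eqref{eq-nonmon} it is at least $2\cdot\frac12=1$ for $\Gamma$. Thus $\Lambda\leqslant\pi_*N\preceq\pi_*R=L-2(T-\pi_*P)$.
\end{proof}

\section{Destabilizing subsheaves of rank one}\label{s-step}

Let $X$ be a projective manifold with a movable class $\alpha$. Let $f\colon X\dashrightarrow Y$ be dominant with irreducible general fibers, and assume that its foliation $\cF$ is zero or has $\mu_{\min}(\cF)>0$. Let $(Y,B)$ be an $\ep$-lc anti-nef pair. If a vertical prime divisor $\Gamma\subset X$ lies over $P_\Gamma$ with multiplicity $m_\Gamma$, we require that
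\begin{equation}\label{eq-adm}
m_\Gamma A(P_\Gamma)\leqslant1.
\end{equation}

Put $Q=T_X/\cF$ and fix an ample line bundle $H$ on $Y$. The line bundle $f^*H$ has a natural flat connection along $\cF$, which lifts $\cF$ to $\cA_{f^*H}$. The quotient $\cE=\cA_{f^*H}/\cF$ is an extension
$$0\to\cO_X\to\cE\to Q\to0,$$
and it agrees with $f^*\cA_H$ on a dense open set.

\begin{prop}\label{prop-step}
Assume that the maximal destabilizing subsheaf $\cM$ of $\cE$ has rank one and positive degree, and put $x=c_1(\cM)$. After blowing up $Y$, there are a fibration $g\colon Y\to Y'$ with general fiber $C\cong\p^1$, a prime divisor $P$ with $P\cdot C=1$, and an effective divisor $\Sigma$ on $X$ with the following properties.
\begin{enumerate}
\item The foliation $\cF'$ of $g\circ f$ has $\mu_{\min}(\cF')>0$. The sheaf $\cE$ has a filtration whose factors are $\cM$, a torsion-free sheaf of rank one and class $\Sigma$, and $T_X/\cF'$.
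\item The horizontal components of $B$ other than $P$ have non-negative coefficients.
\item Let $\lambda=A(P)$, and let $\Sigma^h$ be the sum of the prime divisors of $X$ lying over $P$. Then $\Sigma^h\leqslant\Sigma$, and
$$(1+\lambda)(x+\Sigma-\Sigma^h)+\sum_{\Gamma\leqslant\Sigma^h}(1-m_\Gamma\lambda)\Gamma\preceq c_1(Q).$$
In particular $(1+\lambda)\deg x\leqslant\deg Q$.
\end{enumerate}
\end{prop}

\begin{proof}
The bracket induces a linear map $\cF\otimes\cM\to\cE/\cM$, which vanishes for reasons of slope. So $\cM$ is generically the pull-back of a rank one subsheaf $\cM_Y\subset\cA_H$. As $\deg\cM>0$, the sheaf $\cM$ injects into $Q$. Write the saturation of its image as $\cF'/\cF$, and let $\Sigma$ be the zero divisor of $\cM\to\cF'/\cF$. Then $\mu_{\min}(\cF')>0$, and $\cF'$ is the preimage of a rank one foliation $\cG$ on $Y$. By Theorem \ref{thm-CP}, the leaves of $\cG$ are rational curves. This gives $g$ and proves (1). We blow up further so that every $P_\Gamma$ is a divisor on $Y$.

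The sheaf $\cM_Y$ defines a rational connection on $H|_C$. Since $H\cdot C>0$, it has a pole along some horizontal prime divisor $P$. Near a general point of $P=\{z=0\}$, the sheaf $\cM_Y$ is rationally spanned by $\partial_z+h$, where $h$ has a pole along $P$. At a general point of a divisor $\Gamma=\{u=0\}$ lying over $P$, we may write $z=u^m$. Then $\cF'/\cF$ is generated by $\partial_u$, and $\cM$ is rationally spanned by $\partial_u+mu^{m-1}h$. This still has a pole along $\Gamma$, so $\Sigma^h\leqslant\Sigma$.

Let $\sum'$ denote the sum over those $\Gamma$ for which $P_\Gamma$ is horizontal over $Y'$ and different from $P$. Put $x^+=x+\Sigma-\Sigma^h$. The map $\cF'/\cF\to f^*\cG$ vanishes to order $m_\Gamma-1$ along $\Gamma$ whenever $P_\Gamma$ is horizontal. Therefore
\begin{equation}\label{eq-xplus}
x^+\preceq-f^*(K_\cG+P)-{\sum}'(m_\Gamma-1)\Gamma .
\end{equation}
Since $\deg x^+>0$, the class $f^*(K_\cG+P)$ is not pseudoeffective. By Proposition \ref{prop-Druel}, this forces $P\cdot C=1$. It also forces $f^*P'\neq0$ for every horizontal prime divisor $P'\neq P$, because $K_\cG+P+P'$ is pseudoeffective. Now (2) follows from \eqref{eq-adm}.

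Let $B^\circ$ be the horizontal part of $B$ with $P$ removed. Then $(B^\circ+M)\cdot C=1+\lambda$, so $K_\cG+P+\frac1{1+\lambda}(B^\circ+M)$ is pseudoeffective by Proposition \ref{prop-Druel}. With \eqref{eq-xplus} we get
$$(1+\lambda)x^+\preceq f^*(B^\circ+M)-{\sum}'(m_\Gamma-1)\Gamma=f^*M+{\sum}'\big(1-m_\Gamma A(P_\Gamma)\big)\Gamma.$$
On the other hand, summing over all $\Gamma$ that are vertical over $Y$,
$$c_1(Q)=-f^*K_Y-\sum(m_\Gamma-1)\Gamma=f^*M+\sum\big(1-m_\Gamma A(P_\Gamma)\big)\Gamma.$$
The coefficients in the last sum are non-negative by \eqref{eq-adm}, and (3) follows.
\end{proof}

\section{Proof of the Chern class inequality}\label{s-c2}

Let $X$ be as in Theorem \ref{thm-c2}. By continuity and scaling we may take the $H_i$ very ample. Put $S=H_1\cdots H_{n-2}$. By Theorem \ref{thm-Ou} we may assume that $L^2\cdot S>0$. We use the normalized quantities
$$xy=\frac{x\cdot y\cdot S}{L^2\cdot S},\qquad\deg x=xL,\qquad\tau(\cV)=\frac{(c_1(\cV)^2-2c_2(\cV))\cdot S}{L^2\cdot S}.$$
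We must show that $\tau(T_X)\leqslant\sum s_i^{-2}=0.38206\ldots$

The function $\tau$ is additive in exact sequences. If $\cV$ is torsion-free and semistable, the Bogomolov--Gieseker inequality \cite[Corollary 4.7]{Miy87} reads $\tau(\cV)\leqslant c_1(\cV)^2/\operatorname{rank}\cV$. The Hodge index theorem gives $x^2\leqslant(\deg x)^2$. Hence $\tau(\cV)$ is at most the sum of the squares of the slopes of $\cV$. By Theorem \ref{thm-Ou}, torsion-free quotients of $T_X$ and their extensions by $\cO_X$ have non-negative slopes. For these sheaves,
\begin{equation}\label{eq-tau}
\tau(\cV)\leqslant\mu_{\max}(\cV)\deg\cV\leqslant(\deg\cV)^2.
\end{equation}

\subsection{Two lemmas}

\begin{lemma}\label{lem-first}
Assume that $\tau(T_X)>0.382$, and let $H$ be ample. Then every rank one subsheaf of $T_X$ has degree less than $\frac23$. Moreover, the maximal destabilizing subsheaf of $\cA_H$ has rank one and degree in $(0.475,0.5]$.
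\end{lemma}

\begin{proof}
Let $\mu_1\geqslant\mu_2\geqslant\dots\geqslant0$ be the slopes of $\cA_H$. Their sum is $1$. If $\mu_1>\frac12$, Proposition \ref{prop-step} applies to $f=\mathrm{id}$ and $B=0$, and gives $\lambda<1$. This is impossible on a manifold, so $\mu_1\leqslant\frac12$.

Let $T\subset T_X$ be saturated of rank one, hence invertible. Its preimage $\cV$ in $\cA_H$ has $\tau(\cV)=T^2$. If $\cV$ is semistable, then $T^2\leqslant0$. Otherwise its Harder--Narasimhan factors have classes $x$ and $x'$ with $(x+x')^2\leqslant x^2+x'^2$. Then $xx'\leqslant0$, and
$$T^2\leqslant(x-x')^2\leqslant(2\deg x-\deg T)^2\leqslant(1-\deg T)^2.$$
In both cases $\tau(T_X)\leqslant2(1-\deg T)^2$ by \eqref{eq-tau}, so $\deg T<\frac23$.

We claim that $\mu_1+\mu_2\leqslant\frac56$. Otherwise $\mu_2>\frac13>\mu_3$, and the Harder--Narasimhan filtration has a term $\cV$ of rank two. By the previous paragraph it does not contain $\cO_X$, so it injects into $T_X$. It is closed under the bracket for reasons of slope. Hence the saturation $\cG$ of its image is an algebraically integrable foliation by Theorem \ref{thm-CP}. Let $\Sigma$ be the zero divisor of $\det\cV\to\det\cG$, and use the notation of Proposition \ref{prop-fol}. On $F\setminus B$, the sheaf $\cV$ defines a flat connection on $H$, so $c_1(H)$ vanishes in $H^2(F\setminus B,\Q)$. Thus the big class $\pi^*H|_F$ is a combination of components of $B$, and no covering family of curves avoids $B$. Proposition \ref{prop-fol} gives $\deg\cV=-\deg(K_\cG+\Sigma)\leqslant\frac56$, a contradiction.

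If $\mu_1\leqslant0.475$, the sequence $(\mu_i)$ is majorized by $(0.475,\frac56-0.475,\frac16,0,\dots)$. The squares of these numbers add up to less than $0.382$. Hence $\mu_1>0.475>\mu_2$.
\end{proof}

\begin{lemma}\label{lem-kappa}
For $0<\ep\leqslant1$ put $\beta=\ep/(1+\ep)$. There are functions $\gamma$ and $\kappa=1-2\gamma$ on $(0,1]$, with $\gamma\geqslant 0$, such that:
\begin{enumerate}
\item $\kappa(1)=\sum s_i^{-2}$;
\item $\gamma(\ep)\leqslant\min\{\frac{13}{54},\ep(1-\ep)\}$ if $\ep\leqslant\frac12$, and $\gamma(\ep)<\frac18$ if $\ep\leqslant\frac16$;
\item $a^2+(1-a)^2\kappa(\frac12)\leqslant\kappa(1)-0.4(\frac12-a)$ if $0.475\leqslant a\leqslant\frac12$;
\item $(1-b)^2+b^2\kappa(\ep^2(1-b))\leqslant\kappa(\ep)-2(b-\beta)(1-b-\beta)$ if $\beta\leqslant b\leqslant\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the operator sending a function $\phi$ to $\ep\mapsto(1-\beta)^2+\beta^3\phi(\ep\beta)$. Since $\beta\leqslant\frac12$, it is a contraction of the set of non-increasing functions $(0,1]\to[0,1]$. Let $\phi$ be its fixed point, and put $\gamma(\ep)=\ep\phi(\ep)$. Then
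$$\gamma(\ep)=\beta(1-\beta)+\beta^2\gamma(\ep\beta),\qquad\kappa(\ep)=(1-\beta)^2+\beta^2\kappa(\ep\beta).$$
In particular $t_i^{-2}\kappa(1/t_i)=s_{i+1}^{-2}+t_{i+1}^{-2}\kappa(1/t_{i+1})$, which gives (1).

We have $\gamma(\ep)\leqslant\beta(1-\beta)+\beta^3\ep$. This bound increases with $\ep$, equals $\frac{13}{54}$ at $\frac12$, and equals $\frac{253}{2058}$ at $\frac16$. It is at most $\ep(1-\ep)$ as soon as $3\ep^2+\ep^3\leqslant1$. This proves (2).

With $\eta=\frac12-a\leqslant0.025$ and $\kappa_1=\kappa(\frac12)\leqslant\frac59$, we have
$$\kappa(1)-a^2-(1-a)^2\kappa_1=\eta\big(1-\kappa_1-(1+\kappa_1)\eta\big)\geqslant0.4\eta,$$
which is (3). Finally $b^2\gamma(\ep^2(1-b))=\ep^2b^2(1-b)\phi(\ep^2(1-b))$ is non-decreasing in $b\leqslant\frac12$, and it equals $\beta^2\gamma(\ep\beta)$ at $b=\beta$. This gives (4).
\end{proof}

\subsection{The tower of fibrations}
From now on we assume for a contradiction that $\tau(T_X)>\kappa(1)$. We apply Proposition \ref{prop-step} repeatedly to maps $X\dashrightarrow Y_j$, where $(Y_j,B_j)$ is an $\ep_j$-lc anti-nef pair. The objects at stage $j$ are denoted by $Q_j$, $\cE_j$, $x_j$, $\Sigma_j$, $P_j$ and $\lambda_j$. Put $a_j=\deg x_j$ and
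$$d_j=1-\sum_{i<j}a_i=\sum_{i<j}\deg\Sigma_i+\deg Q_j.$$

We start with $(Y_0,B_0)=(X,0)$ and $\ep_0=1$. By Lemma \ref{lem-first}, the proposition applies, and $0.475<a_0\leqslant\frac12$. Now $\lambda_0$ is a positive integer with $(1+\lambda_0)a_0\leqslant1$, so $\lambda_0=1$. Theorem \ref{thm-Fil} and Lemma \ref{lem-base}(1) give $(Y_1,B_1)$ with $\ep_1=\frac12$. Put $\eta_0=\frac12-a_0$.

At a stage $j\geqslant1$ we stop unless $\dim Y_j>0$ and $\mu_{\max}(\cE_j)>d_j/2$. If we do not stop, the maximal destabilizing subsheaf has rank one, and the proposition applies. Put
$$b_j=\frac{d_{j+1}}{d_j}<\frac12,\qquad\beta_j=\frac{\ep_j}{1+\ep_j},\qquad\eta_j=b_j-\beta_j,\qquad\ep_{j+1}=\ep_j^2(1-b_j).$$
We have $(1+\lambda_j)(1-b_j)\leqslant1$ and $\lambda_j\geqslant\ep_j$. Hence $\lambda_j<1$ and $\eta_j\geqslant0$. Unless $Y_{j+1}$ is a point, Theorem \ref{thm-Fil} and Lemma \ref{lem-base}(1) give an $\ep_{j+1}$-lc anti-nef pair $(Y_{j+1},B_{j+1})$. Condition \eqref{eq-adm} passes from each stage to the next by the formula in Theorem \ref{thm-Fil}. By induction $\ep_j\leqslant1/t_j$.

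Let $k$ be the last index for which $x_k$ is defined. For $0\leqslant l\leqslant k$, Lemma \ref{lem-kappa} gives
\begin{equation}\label{eq-up}
\sum_{j\leqslant l}a_j^2+\kappa(\ep_{l+1})d_{l+1}^2\leqslant\kappa(1)-0.4\eta_0-2\sum_{j=1}^ld_j^2\eta_j(1-b_j-\beta_j).
\end{equation}
Proposition \ref{prop-step}(1) and \eqref{eq-tau} give
\begin{equation}\label{eq-low}
\kappa(1)<\sum_{j\leqslant l}(x_j^2+\Sigma_j^2)+\tau(Q_{l+1})\leqslant\sum_{j\leqslant l}x_j^2+d_{l+1}^2.
\end{equation}
Comparing \eqref{eq-up} for $l=j-1$ with \eqref{eq-low} for $l=j$, we find $b_j(1-b_j)<\gamma(\ep_j)$. By Lemma \ref{lem-kappa}(2), for $1\leqslant j\leqslant k$,
\begin{equation}\label{eq-b}
b_j<\ep_j,\qquad b_j<0.41,\qquad1-b_j-\beta_j>\tfrac14.
\end{equation}

Write $d=d_{k+1}$, $\gamma'=\gamma(\ep_{k+1})$ and $\kappa'=1-2\gamma'>\frac12$. Taking $l=k$ in both inequalities yields
\begin{equation}\label{eq-def}
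\sum_{j\leqslant k}(a_j^2-x_j^2)+0.4\eta_0+\frac12\sum_{j=1}^kd_j^2\eta_j<2\gamma'd^2,
\end{equation}
where every term is non-negative. It also yields $\kappa'd^2<\sum_{j\leqslant k}\Sigma_j^2+\tau(Q_{k+1})$. By the stopping rule, $\tau(Q_{k+1})\leqslant\frac d2\deg Q_{k+1}$. So some $i\leqslant k$ has $\Sigma_i^2>\kappa'd\deg\Sigma_i$, and therefore
\begin{equation}\label{eq-big}
\deg\Sigma_i\geqslant\sqrt{\Sigma_i^2}>\kappa'd.
\end{equation}
The foliation of $X\dashrightarrow Y_1$ has class $T=x_0+\Sigma_0$. If $k=0$, then $\deg T>1-d_1/2>\frac23$, against Lemma \ref{lem-first}. Hence $k\geqslant1$ and $\gamma'<\frac18$.

\subsection{Multiplicities}
Put $t=t_k$.

\begin{lemma}\label{lem-mult}
We have $(t-1)\ep_k\geqslant\frac12$. Every component $\Gamma$ of $\Sigma_k^h$ has multiplicity $m_\Gamma\leqslant t$ over $Y_k$. If $m_\Gamma=t$, then $\Gamma$ has multiplicity $2$ over $Y_1$.
\end{lemma}

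\begin{proof}
By \eqref{eq-adm} we have $m_\Gamma\ep_k\leqslant1$. This settles the case $k=1$, so let $k\geqslant2$.

We have $\gamma'd^2\leqslant\ep_k^4d_k^2$ and $d_j\geqslant2^{k-j}d_k$. So \eqref{eq-def} gives $\sum_{j=1}^{k-1}4^{k-1-j}\eta_j<t^{-4}$. Put $\rho_j=1-t_j\ep_j$. Then $\rho_1=0$. Moreover $t_{j+1}\ep_{j+1}\geqslant(t_j\ep_j)^2(1-\frac32\eta_j)$, so that $\rho_{j+1}\leqslant2\rho_j+\frac32\eta_j$. Hence $\rho_j\leqslant\frac32t^{-4}$ for $1\leqslant j\leqslant k$. In particular $\ep_k>\frac1{t+1}$, which proves the first two assertions.

Let $1\leqslant j<k$, and put $q=t_j$ and $\nu=1/t_{j+1}$. Then $t^{-4}\leqslant\nu/216$. Thus
$$\ep_j\geqslant\frac1q-\frac\nu{216},\qquad\lambda_j\leqslant\frac{b_j}{1-b_j}\leqslant\ep_j+3\eta_j\leqslant\frac1q+\frac\nu{72},$$
and Lemma \ref{lem-base}(2) applies to $Y_j\to Y_{j+1}$. Let $\Gamma$ lie over the divisor $E_j$ over $Y_j$ with multiplicity $m_j$. Suppose that $m_{j+1}=t_{j+1}$. Then $e(E_j)=m_{j+1}/m_j$ divides $q(q+1)$, and $\psi(E_j)\leqslant\nu$ by \eqref{eq-adm}. So $e(E_j)=q+1$, that is, $m_j=t_j$. Descending induction from $m_k=t_k$ gives $m_1=2$.
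\end{proof}

\subsection{Conclusion}
By \eqref{eq-def} we have $x_j^2>a_j^2-d^2/4>0$. Put $u_j=\sqrt{x_j^2}$ and $w_j=a_j-u_j\geqslant0$. Since $d\leqslant d_2<0.41\cdot0.525$, we have $u_0>0.46$.

Represent $S$ by a very general complete intersection surface. The finitely many pseudoeffective classes and prime divisors used below remain pseudoeffective and prime on $S$. Let $\Pi$ be the positive part of the Zariski decomposition of the big class $x_0|_S$, rescaled so that $\Pi^2=1$. Before rescaling, it has degree at most $a_0$ and square at least $u_0^2$. Together with the Hodge index theorem and \eqref{eq-big}, this gives
\begin{equation}\label{eq-Pi}
L\Pi\leqslant a_0/u_0,\qquad x_j\Pi\geqslant u_j,\qquad\Sigma_i\Pi\geqslant\kappa'd.
\end{equation}
Moreover $\Gamma\Pi=0$ for each of our prime divisors $\Gamma$ with $x_0\Gamma\leqslant0$.

Let $\Lambda$ be the sum of the components $\Gamma$ of $\Sigma_k^h$ with $m_\Gamma=t$ and $T\Gamma>0$. Lemmas \ref{lem-mult} and \ref{lem-double} give $\Lambda\preceq L-2(T-\Sigma_0^h)\preceq L-2x_0$. Hence
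\begin{equation}\label{eq-Lambda}
0\leqslant\Lambda\Pi\leqslant a_0/u_0-2u_0.
\end{equation}
Any other component with $m_\Gamma=t$ has $T\Gamma\leqslant0$. So either it is a component of $\Sigma_0$, or $x_0\Gamma\leqslant0$ and thus $\Gamma\Pi=0$.

Write $\lambda=\lambda_k$ and $c=\max\{0,1-(t-1)\lambda\}$. By Lemma \ref{lem-mult} we have $c\leqslant\frac12$. Proposition \ref{prop-step}(3) at stage $k$ gives
$$\sum_{j<k}x_j+(1+\lambda)x_k+\Psi\preceq L,$$
where
$$\Psi=\sum_{j<k}\Sigma_j+(\Sigma_k-\Sigma_k^h)+\sum_{\Gamma\leqslant\Sigma_k^h}(1-m_\Gamma\lambda)\Gamma.$$
We have $\Psi\Pi\geqslant c(\Sigma_i-\Lambda)\Pi$. This is clear if $i<k$. If $i=k$, it follows from the previous paragraph, since $1-m_\Gamma\lambda\geqslant c$ whenever $m_\Gamma\leqslant t-1$. Intersecting with $\Pi$ and using \eqref{eq-Pi} and \eqref{eq-Lambda}, we obtain
$$\sum_{j<k}u_j+(1+\lambda)u_k+c\kappa'd\leqslant\frac{3a_0}{2u_0}-u_0=1+\eta_0+\Big(1+\frac3{2u_0}\Big)w_0.$$

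By \eqref{eq-b} we have $tb_k<1$, that is, $a_k>(t-1)d$. Since $\lambda\geqslant\ep_k$ and $\ep_k\leqslant1/t$, it follows that $\lambda a_k+c\kappa'd\geqslant\ep_ka_k+\kappa'd/t$. Furthermore $\sum_{j\leqslant k}a_j=1-d$ and $d-\ep_ka_k=(1+\ep_k)d_k\eta_k$. Substituting, we arrive at
$$\frac{\kappa'd}t\leqslant(1+\ep_k)d_k\eta_k+\eta_0+\Big(2+\frac3{2u_0}\Big)w_0+\sum_{0<j<k}w_j+(1+\lambda)w_k.$$

Multiply this by $d_k$, which is less than $0.525$. Each term on the right is then at most three times the matching term of \eqref{eq-def}. For the first two terms this is clear. For the others we use $a_j^2-x_j^2=(a_j+u_j)w_j$ and
\begin{gather*}
d_k\Big(2+\frac3{2u_0}\Big)<2.77<3(a_0+u_0),\qquad d_k\leqslant a_j\quad(0<j<k),\\
(1+\lambda)d_k\leqslant\frac{a_k}{(1-b_k)^2}<3a_k.
\end{gather*}
Therefore $\kappa'dd_k/t<6\gamma'd^2$, and so
$$1-2\gamma'=\kappa'<6\gamma'tb_k\leqslant 6\gamma'.$$
This contradicts $\gamma'<\frac18$, and proves the inequality in Theorem \ref{thm-c2}. \qed

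\section{Optimality of the constant}\label{s-ex}

\begin{proof}[End of the proof of Theorem \ref{thm-c2}]
Fix $r\geqslant1$. In $\Z^r$ put $w=-(1,\dots,1)$ and $v_i=w+s_ie_i$. These are the vertices of a reflexive simplex, and $\sum v_i/s_i+w/t_r=0$. This simplex has a regular unimodular triangulation (see \cite{Singh} or \cite[Theorem 3.5]{CCJP}). The cones $\sigma$ over the induced triangulation of its boundary form a smooth projective fan.

In $\Z^r\oplus\Z^2$ put $p_1=(0;1,0)$, $p_2=(0;0,1)$ and $p_3=(3w;-1,-1)$. The cones $\sigma+\langle p_i,p_j\rangle$ define a smooth projective toric bundle $X$ over $\p^2$, of dimension $n=r+2$. Its fan refines the fan over the faces of the simplex with vertices $v_1,\dots,v_r,p_1,p_2,p_3$. Let $\overline X$ be the toric Fano variety of this last fan. Since $w$ is the barycenter of the $p_j$, all ray generators of $X$ lie on the boundary of that simplex. Thus $X\to\overline X$ is crepant, $\overline X$ is Gorenstein, and $-K_X$ is nef and big.

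The edges of the simplex are primitive, because the $s_i$ are pairwise coprime and the edges through a $p_j$ have primitive image in $\Z^2$. Hence $\overline X$ is smooth in codimension $2$. By the relation $\sum v_i/s_i+\sum p_j/(3t_r)=0$, its invariant prime divisors are numerically $-K_{\overline X}/s_i$ for $1\leqslant i\leqslant r$, together with three copies of $-K_{\overline X}/(3t_r)$. On the smooth locus, $c_2$ is their second elementary symmetric function. Computing on a general complete intersection surface in $\overline X$, we find
$$\frac{c_2(X)\cdot c_1(X)^{n-2}}{c_1(X)^n}=\frac12\Big(1-\sum_{i=1}^r\frac1{s_i^2}-\frac1{3t_r^2}\Big).$$
This tends to $\gamma_\infty$ as $r\to\infty$. For $r=2$, the manifold $X$ is a crepant resolution of $\p(1,1,1,6,9)$, and the ratio is $\frac{17}{54}<\frac13$.
\end{proof}

\end{document}
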